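\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\op}[1]{\|#1\|_{\mathrm{op}}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title{Central-Path Rescaling and Semidefinite Programming\\ in Matrix Multiplication Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

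\begin{document}
\maketitle

\begin{abstract}
We study the arithmetic complexity of solving a dense semidefinite program (SDP) with $n\times n$ matrices and $m\ge n$ constraints to accuracy $\eps$. We give a randomized algorithm whose expected cost is $\Ot\big((m^{\omega-1}n^2+m^{(\omega-1)/2}n^3)\log(1/\eps)\big)$, where $\omega$ is the exponent of matrix multiplication. For $m=\Theta(n^2)$ this is $\Ot(m^\omega\log(1/\eps))$ whatever the value of $\omega$, which removes the term $m^{2+1/4}$ from the bound of Huang, Jiang, Song, Tao and Zhang. With $\omega\le 9/4$, the algorithm is faster by a polynomial factor than their method, and than that of Jiang, Kathuria, Lee, Padmanabhan and Song, whenever $m=n^a$ with $4/3<a<2$. We build on the observation of Xiong and Freund that central-path Hessian rescaling gives the primal-dual sublevel sets a geometry that suits first-order methods. We measure this geometry in the trace norm, and we design a first-order method for the rescaled problem that reads only a small random sample of the primal and dual equations at each step.
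\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the number of arithmetic operations needed to solve the semidefinite program (SDP)
\begin{equation}\tag{P}\label{P}
\min_{X\in\Sn}\ \ip{C}{X}\quad\text{s.t.}\ \ \ip{A_i}{X}=b_i\ \ (i=1,\dots,m),\quad X\succeq0\ ,
\end{equation}
where $\Sn$ is the space of real symmetric $n\times n$ matrices and $A_1,\dots,A_m\in\Sn$ are linearly independent. Problems of this form arise throughout control, statistics and combinatorial optimization \cite{VB}. We treat the data as dense, so that the input has size $\Theta(mn^2)$, and we consider only methods whose cost is logarithmic in $1/\eps$, where $\eps$ is the accuracy. In this introduction we omit the factor $\log(1/\eps)$ and all subpolynomial factors.

Interior-point methods (IPMs) solve \eqref{P} in about $\sqrt n$ Newton steps \cite{Renegar}. One step, carried out by scaling the $A_i$ and then forming and factoring their Gram matrix, costs
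\begin{equation}\label{eq:T}
\T:=mn^\omega+m^{\omega-1}n^2
\end{equation}
operations. The fastest IPMs amortize this work across steps. Jiang, Kathuria, Lee, Padmanabhan and Song \cite{JKLPS} obtain a total cost of $\sqrt n\,(mn^2+m^\omega+n^\omega)$, and Huang, Jiang, Song, Tao and Zhang \cite{HJSTZ} obtain $\sqrt n\,(m^2+n^4)+m^\omega+n^{2\omega}$.

Both bounds are at least $\sqrt n\cdot mn^2$, the cost of reading the input once per Newton step. For $m=\Theta(n^2)$ the second bound is $m^\omega+m^{2+1/4}$, and $m^{2+1/4}$ is exactly this reading cost. That term was of lower order when \cite{HJSTZ} appeared. It no longer is, since $\omega\le9/4$ has now been proved \cite{OpenAI,DLSW}, and further progress on $\omega$ would leave the bound unchanged.

Xiong and Freund \cite{XF} propose a different use of a matrix factorization. They rescale a conic program by the barrier Hessian at one point of the central path, and show that the primal-dual sublevel set through that point then has a ratio of diameter to conic radius of the order of the barrier parameter. With the equality constraints orthonormalized as well, a first-order method can make substantial progress without another factorization. For SDP the ratio is $O(n)$, and each iteration of their method reads the whole input. So their result does not by itself improve the bounds above. It does, however, leave an inner problem that is well conditioned and whose data stay fixed, and such a problem is a natural candidate for sampling.

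These considerations lead to two questions. Can an SDP with $m=\Theta(n^2)$ constraints be solved in time $m^\omega$ for every value of $\omega$? And can the cost of a high-accuracy method be brought polynomially below $\sqrt n\cdot mn^2$ for some $m\ge n$? We answer both in the affirmative.

\subsection{Outline and summary of results}

In Section \ref{sec:prelim} we describe the rescaling, measure the distance to a later central point in the rescaled sublevel set, and introduce a residual that certifies proximity to the central path.

In Section \ref{sec:inner} we present a sampled first-order method for the rescaled problem. Its cost depends on the spectral norms of the matrices in which the primal and dual equations are written. In Section \ref{sec:frame} we show how to make these norms small, while keeping the total number of nonzeros nearly linear in the input size, in $\Ot(\T)$ operations.

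In Section \ref{sec:overall} we combine these parts. Our main result, Theorem \ref{thm:main}, solves \eqref{P} for $m\ge n$ at an expected cost of
\begin{equation}\label{eq:headline}
m^{\omega-1}n^2+m^{(\omega-1)/2}n^3\ .
\end{equation}
When $m\ge n^{2/(\omega-1)}$, which is $m\ge n^{8/5}$ for $\omega=9/4$, this is the cost $\T$ of a single Newton step. Table \ref{tab} compares the bounds. For $\omega=9/4$ and $m=\Theta(n^a)$, the bound \eqref{eq:headline} is better than both earlier bounds when $4/3<a<2$. At $a=2$ it ties with \cite{HJSTZ}, and it is better for every smaller $\omega$. For $\omega=9/4$ and $a\le4/3$ we obtain no improvement.

\begin{table}[htbp]
\centering
\begin{tabular}{lccccc}
\toprule
& \multicolumn{4}{c}{$\omega=9/4$} & if $\omega=2$\\
\cmidrule(lr){2-5}\cmidrule(lr){6-6}
& $a=1.5$ & $a=1.6$ & $a=1.8$ & $a=2$ & $a=2$\\
\midrule
Jiang et al.\ \cite{JKLPS} & 4 & 4.1 & 4.55 & 5 & 4.5\\
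Huang et al.\ \cite{HJSTZ} & 4.5 & 4.5 & 4.5 & 4.5 & 4.5\\
Theorem \ref{thm:main} & 3.9375 & 4 & 4.25 & 4.5 & 4\\
\bottomrule
\end{tabular}
\caption{Exponent of $n$ in the operation count when $m=\Theta(n^a)$.}\label{tab}
\end{table}

\subsection{Other related work}

Cutting-plane methods \cite{LSW,JLSW} solve \eqref{P} at cost $m(mn^2+m^2+n^\omega)$, which is never smaller than \eqref{eq:headline} for $m\ge n$. Song and Zhang \cite{SZ} recently introduced a matrix Lee--Sidford barrier and used it to speed up SDP. Barriers of that type reduce the number of iterations when $m<n$. We have not been able to check the running-time statements of \cite{SZ}, and Table \ref{tab} does not include them. For linear programming, about which we claim nothing new, see \cite{CLS,BLLSSSW}. The sublevel-set analysis of \cite{XF} is also presented in \cite{XF2}.

Several ingredients of our method come from earlier work. Iterating on pairs $(X,X^{-1})$, and measuring their distance to the central path by the divergence \eqref{eq:div}, are ideas of Permenter \cite{Permenter}; Lemmas \ref{lm:move} and \ref{lm:test} are close to his estimates. Our residual is the one behind Spingarn's method of partial inverses \cite{Spingarn}, and splitting methods were applied to barrier subproblems in \cite{ABIP}. Our inner iteration is mirror descent with the spectral hypentropy of \cite{GHS}. It samples equations as in randomized Kaczmarz methods \cite{SV,SL}, and it is analyzed in local norms, as are the game solvers of \cite{CJST}. Section \ref{sec:frame} combines tree-structured QR factorization \cite{ABCR,DGHL} with the randomized Hadamard transform \cite{AC}. Our contribution is the analysis of this sampled iteration on the rescaled problem, and the complexity bound that follows.

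\subsection{Notation and model of computation}

We write $\ip{X}{Y}=\tr(XY)$, and $\|\cdot\|$ and $\op{\cdot}$ denote the Frobenius and spectral norms. We set $\mathcal AX:=(\ip{A_i}{X})_{i=1}^m$. The notation $\Ot(\cdot)$ hides powers of $\log(2n)$. In formal statements, $\omega\in[2,3]$ is any number such that $k\times k$ matrices can be multiplied in $O(k^\omega)$ operations. Then inversion, and the full QR factorization of a matrix of any rank with $O(k)$ rows and columns, cost $\Ot(k^\omega)$ operations for $k\le n^2$; see \cite[Section 4]{DDH}. We count exact arithmetic operations, square roots, comparisons and random draws at unit cost. We do not study bit complexity.

\section{Preliminaries: The Central Path, and Rescaling}\label{sec:prelim}

\subsection{The rescaled problem}

A matrix $S$ is dual feasible if $S\succeq0$ and $S\in C+\operatorname{span}\{A_i\}$. The duality gap of a feasible pair $(X,S)$ is $\ip XS$. The following assumption is in force everywhere except in Theorem \ref{thm:main}.

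\begin{assumption}\label{as}
The primal and the dual problem each have a positive definite feasible solution.
\end{assumption}

For each $\mu>0$ there is then a unique feasible pair with $X(\mu)S(\mu)=\mu I$, and these pairs form the central path \cite{Renegar}. Put $Z(\mu):=X(\mu)/\sqrt\mu$, so that $Z(\mu)^{-1}=S(\mu)/\sqrt\mu$.

\begin{definition}[Rescaled problem]\label{def:rescale}
For $\mu>0$ and an invertible matrix $G$, let
\[
\bar A_i:=G^\top A_iG,\qquad \bar b:=b/\sqrt\mu,\qquad \bar C:=G^\top CG/\sqrt\mu,\qquad L:=\operatorname{span}\{\bar A_1,\dots,\bar A_m\}\ ,
\]
and let $P$ and $P^\perp$ be the orthogonal projections onto $L$ and $L^\perp$. The target of $(\mu,G)$ is $Z:=G^{-1}Z(\mu)G^{-\top}$.
\end{definition}

The target satisfies $\ip{\bar A_i}{Z}=\bar b_i$ for all $i$, and $Z^{-1}\in\bar C+L$. Although $Z$ is unknown, $PZ$ is therefore the minimum-norm solution of the rescaled equations, and $P^\perp Z^{-1}=P^\perp\bar C$. These two matrices and all the $\bar A_i$ can be computed in $\Ot(\T)$ operations.

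If $GG^\top=Z(\mu)$, then $Z=I$, and Definition \ref{def:rescale} is the Hessian rescaling of \cite[Section 5]{XF} up to a scalar and an orthogonal change of basis. Every feasible pair of the rescaled problem then satisfies $\ip{X-I}{S-I}=0$, that is,
\begin{equation}\label{eq:level}
\tr X+\tr S=n+\ip XS\ .
\end{equation}
Thus the sublevel set through the central point has size $O(n)$ in the trace norm, and not only in the Euclidean norm used in \cite{XF}. This stronger bound is what allows sampling.

\subsection{Distances in the rescaled sublevel set}

For $X,Y\succ0$ define
\begin{equation}\label{eq:div}
\Delta(X,Y):=\tr(XY^{-1})+\tr(YX^{-1})-2n=-\ip{X-Y}{X^{-1}-Y^{-1}}\ .
\end{equation}
This divergence is symmetric, nonnegative, and invariant under simultaneous congruence. The following elementary estimates are proved in Appendix \ref{app:div}.

\begin{lemma}\label{lm:div}
Let $Y\succ0$ and $\delta:=\Delta(Y,I)$. Then:
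\begin{enumerate}
\item[(a)] $\|Y-I\|^2+\|Y^{-1}-I\|^2\le\delta(2+\delta)\le(1+\delta)^2$;
\item[(b)] $\|\log Y\|^2\le\delta$ and $\op{\log Y}\le\ln(2+\delta)$;
\item[(c)] $|\ip{B}{Y^{\pm1}-I}|\le\sqrt\delta\,\|B\|+\delta\op B$ for all $B\in\Sn$;
\item[(d)] $\ip{Y-Y^{-1}}{\log Y}\le\delta\,(2+\ln(2+\delta))$;
\item[(e)] if $W\succ0$ and $\Delta(W,I)\le1$, then $\Delta(W,Y)\le3+3\delta$.
\end{enumerate}
\end{lemma}

The next lemma applies the identity behind \eqref{eq:level} to a later point of the central path.

\begin{lemma}\label{lm:move}
Let $\theta>0$ and $\mu':=\mu/(1+\theta)^2$, and let $Z$ and $Z'$ be the targets of $(\mu,G)$ and $(\mu',G)$. If $\Delta(I,Z)\le1$, then $\Delta(I,Z')\le3+3n\theta^2$.
\end{lemma}
\begin{proof}
Feasibility gives $\ip{X(\mu)-X(\mu')}{S(\mu)-S(\mu')}=0$, and so $\ip{X(\mu)}{S(\mu')}+\ip{X(\mu')}{S(\mu)}=n(\mu+\mu')$. Hence
\[
\Delta(Z,Z')=\frac{n(\mu+\mu')}{\sqrt{\mu\mu'}}-2n=\frac{n\theta^2}{1+\theta}\le n\theta^2\ .
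\]
Now apply Lemma \ref{lm:div}(e) after a congruence that maps $Z$ to $I$.
\end{proof}

\subsection{A residual for the rescaled problem}

For $X\succ0$ define
\begin{equation}\label{eq:res}
r(X):=P(X-Z)-P^\perp(X^{-1}-Z^{-1})\ .
\end{equation}
The two terms measure how far $X$ is from the primal equations and how far $X^{-1}$ is from the dual equations. Both can be evaluated without knowing $Z$.

\begin{lemma}\label{lm:identity}
Let $u:=X-Z$ and $v:=X^{-1}-Z^{-1}$. Then $\|r(X)\|^2\le\|u\|^2+\|v\|^2$ and
\[
\ip{u-v}{r(X)}=\|r(X)\|^2+\Delta(X,Z)\ .
\]
\end{lemma}
\begin{proof}
We have $\|r(X)\|^2=\|Pu\|^2+\|P^\perp v\|^2$, which gives the inequality. Also
\[
\ip{u-v}{Pu-P^\perp v}=\|r(X)\|^2-\ip{u}{P^\perp v}-\ip{Pu}{v}=\|r(X)\|^2-\ip uv\ ,
\]
and $-\ip uv=\Delta(X,Z)$ by \eqref{eq:div}.
\end{proof}

We call $(\mu,G)$ \emph{centered} if $\|r(I)\|\le1/2$. This can be tested in $\Ot(\T)$ operations.

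\begin{lemma}\label{lm:test}
If $\Delta(I,Z)\le1/10$, then $(\mu,G)$ is centered. If $(\mu,G)$ is centered, then $\Delta(I,Z)\le1$, and
\begin{equation}\label{eq:output}
X:=\sqrt\mu\,G\big(I-P(I-Z)\big)G^\top,\qquad S:=\sqrt\mu\,G^{-\top}\big(I-P^\perp(I-Z^{-1})\big)G^{-1}
\end{equation}
is a feasible pair for the original problem with $\ip XS\le3n\mu$.
\end{lemma}
\begin{proof}
Let $\delta:=\Delta(I,Z)$, $u:=I-Z$ and $v:=I-Z^{-1}$. Lemmas \ref{lm:identity} and \ref{lm:div}(a) give $\|r(I)\|^2\le\delta(2+\delta)$, which proves the first claim. By the Cauchy--Schwarz inequality,
\[
\delta=-\ip{Pu}{v}-\ip{u}{P^\perp v}\le\|r(I)\|\sqrt{\|u\|^2+\|v\|^2}\le\|r(I)\|\sqrt{\delta(2+\delta)}\ .
\]
So $\|r(I)\|\le1/2$ implies $\delta\le2/3$. In that case $I-Pu$ and $I-P^\perp v$ have all their eigenvalues in $[1/2,3/2]$. They lie in $Z+L^\perp$ and $Z^{-1}+L$, respectively. Thus the pair \eqref{eq:output} is feasible, and its gap is at most $\frac94n\mu$.
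\end{proof}

\section{Complexity of a Sampled First-Order Method on the Rescaled Problem}\label{sec:inner}

In this section $(\mu,G)$ is fixed, and we seek a matrix whose divergence from $Z$ is a constant factor smaller than $\Delta(I,Z)$. We write the primal and dual equations in the following form.

\begin{definition}[Adapted frame, flatness]\label{def:frame}
A finite family $(B_i)$ in $\Sn$ is an adapted frame if each $B_i$ lies in $L$ or in $L^\perp$, each $\|B_i\|\le1$, and $\sum_i\ip{B_i}{Y}B_i=Y$ for all $Y\in\Sn$. Its size is the number of its elements plus the total number of their nonzero entries. It is $\beta$-flat if $\op{B_i}^2\le\beta$ for all $i$.
\end{definition}

An adapted frame satisfies $\sum_i\ip{B_i}{Y}^2=\|Y\|^2$. Moreover
\begin{equation}\label{eq:coef}
\ip{B_i}{r(X)}=\begin{cases}\ip{B_i}{X-PZ}&\text{if }B_i\in L,\\ \ip{B_i}{\bar C-X^{-1}}&\text{if }B_i\in L^\perp,\end{cases}
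\end{equation}
so one coefficient of the residual costs only a pass over the nonzeros of $B_i$.

Our method is a sampled version of the iteration $\Theta\leftarrow\Theta-\eta\,r(e^\Theta)$. Given $D\ge100$ and $\beta\in(0,1]$, set
\begin{equation}\label{eq:param}
\ell:=1+\ln(2+D),\quad R:=100D\ell,\quad \eta:=\frac1{16R},\quad p:=\min\Big\{1,\beta+\frac1R\Big\},\quad K:=\lceil80R\ell\rceil\ .
\end{equation}
To use only arithmetic operations, we replace $e^{x/2}$ by a Taylor polynomial $\pi(x)$ of even degree, which is positive on all of $\mathbb R$. By Taylor's theorem, a degree of $O(\log(nR))$ ensures that
\begin{equation}\label{eq:taylor}
(1+\zeta)^{-1}\le\pi(x)^2e^{-x}\le1+\zeta\quad\text{for }|x|\le\ln(2+R),\qquad\text{where }\zeta:=(nR)^{-4}\ .
\end{equation}

\begin{algorithm}[htbp]
\SetAlgoLined
{\bf Input:} A rescaled problem, an adapted frame $(B_i)$, and parameters $D$ and $\beta$\;
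Set $\Theta_0\gets0$, and draw $\kappa$ uniformly from $\{0,\dots,K-1\}$\;
\For{$k=0,\dots,K-1$}{
Compute $\hat X\gets\pi(\Theta_k)^2$ and $\hat X^{-1}$\;
Form $\mathcal I$ by including each index $i$ independently with probability $p$\;
$\Theta_{k+1}\gets\Theta_k-\frac\eta p\sum_{i\in\mathcal I}\ip{B_i}{r(\hat X)}B_i$, using \eqref{eq:coef}\;
}
{\bf Output:} $F:=\pi(\Theta_\kappa)$
\caption{Sampled centering}\label{alg:inner}
\end{algorithm}

\subsection{Computational guarantee}

\begin{theorem}\label{thm:inner}
Suppose that the frame is $\beta$-flat and that $\Delta_0:=\Delta(I,Z)\le D$. Then there is an event $\mathcal E$ such that the output $F$ of Algorithm \ref{alg:inner} satisfies
\begin{equation}\label{eq:inner}
\Pr(\mathcal E)\ge1-\frac{\Delta_0+1}{50D}\qquad\text{and}\qquad\E\big[\Delta(F^2,Z)\,\mathbf 1_{\mathcal E}\big]\le\frac{\Delta_0}4+10^{-3}\ .
\end{equation}
Whether or not these two hypotheses hold, $F\succ0$. If $D=O(n)$ and the frame has $O(n^2)$ elements and size $s$, then the expected number of operations is $\Ot\big(Dn^\omega+(1+D\beta)s\big)$.
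\end{theorem}

The number of iterations is nearly linear in $D$. For a constant-factor reduction of the gap we have $D=O(n)$, which matches the ratio of diameter to conic radius in \cite{XF}. The saving is in the number of passes over the frame, which is only $\Ot(1+D\beta)$. There are two reasons. The sampling error is proportional to the residual, so the term $\|r(X)\|^2$ in Lemma \ref{lm:identity} can absorb it. And the large eigenvalues of $X$ and $X^{-1}$ have bounded sum, so they interact with that error only through the spectral norms of the $B_i$.

\subsection{Lemmas for the proof of Theorem \ref{thm:inner}}

We assume the hypotheses of Theorem \ref{thm:inner} in this subsection. We use the following standard results.

\begin{fact}[{\cite[Section 2, Corollary 3.3 and Theorem 4.1]{Tropp}}]\label{fact}
Let $H,H',E_j\in\Sn$ be fixed.
\begin{enumerate}
\item[(a)] $\tr e^{H+H'}\le\ip{e^H}{e^{H'}}$, and $H\preceq H'$ implies $\tr e^H\le\tr e^{H'}$.
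\item[(b)] For independent bounded random $Y_i\in\Sn$, $\ \E\tr\exp(H+\sum_iY_i)\le\tr\exp(H+\sum_i\log\E e^{Y_i})$.
\item[(c)] If $\op{\sum_jE_j^2}\le\sigma^2$ and the $\xi_j$ are independent uniform signs, then $\Pr(\op{\sum_j\xi_jE_j}\ge t)\le2n\,e^{-t^2/(2\sigma^2)}$ for all $t\ge0$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lm:mgf}
Let $Y_i\in\Sn$ be independent with $\op{Y_i}\le1$, and suppose that $M:=\sum_i\E Y_i$ and $Q:=\sum_i\E Y_i^2$ have spectral norm at most $1/2$. Then for every $H\in\Sn$,
\[
\E\tr\exp\Big(H+\sum_iY_i\Big)\le\tr e^H+\ip{e^H}{M+2M^2+2Q}\ .
\]
\end{lemma}
\begin{proof}
Since $\ln x\le x-1$ for $x>0$, and $e^x\le1+x+x^2$ on $[-1,1]$, we have $\log\E e^{Y_i}\preceq\E Y_i+\E Y_i^2$. By Fact \ref{fact}(b) and (a), the left-hand side is at most $\ip{e^H}{e^{M+Q}}$. Finally $e^{M+Q}\preceq I+M+Q+(M+Q)^2$, and $(M+Q)^2\preceq2M^2+2Q^2\preceq2M^2+Q$.
\end{proof}

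Let $\psi(\Theta):=\Delta(e^\Theta,I)=\tr e^\Theta+\tr e^{-\Theta}-2n$. This function is convex, with gradient $e^\Theta-e^{-\Theta}$. Our potential is its Bregman divergence from $\log Z$:
\[
V(\Theta):=\psi(\Theta)-\Delta_0-\ip{Z-Z^{-1}}{\Theta-\log Z}\ \ge\ 0\ .
\]

\begin{lemma}\label{lm:V}
We have $V(0)\le\ell\Delta_0$, and $V(\Theta)\ge R/2$ whenever $\psi(\Theta)\ge R$.
\end{lemma}
\begin{proof}
Since $V(0)=\ip{Z-Z^{-1}}{\log Z}-\Delta_0$, the first claim follows from Lemma \ref{lm:div}(d). For the second, write $\psi:=\psi(\Theta)$, and note that $V(\Theta)=V(0)+\psi-\ip{Z-Z^{-1}}{\Theta}$ with $V(0)\ge0$. Lemma \ref{lm:div}(c) for $Z$ and Lemma \ref{lm:div}(b) for $e^\Theta$ give
\[
\frac{\ip{Z-Z^{-1}}{\Theta}}{\psi}\le2\sqrt{\frac D\psi}+\frac{2D\ln(2+\psi)}{\psi}\ .
\]
The right-hand side decreases in $\psi$. At $\psi=R$ it is below $1/2$, because $R=100D\ell$ and $\ln(2+R)\le\ln101+\ln D+\ln\ell\le3\ell$. Hence $V(\Theta)\ge\psi/2$.
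\end{proof}

\begin{lemma}[One iteration]\label{lm:step}
If $\psi(\Theta_k)\le R$, then conditionally on the past,
\[
\E\,V(\Theta_{k+1})\le V(\Theta_k)-\eta\,\Delta(e^{\Theta_k},Z)+\eta/R\ .
\]
\end{lemma}
\begin{proof}
Write $X:=e^{\Theta_k}$, $u:=X-Z$, $v:=X^{-1}-Z^{-1}$, $r:=r(X)$, $\hat r:=r(\hat X)$ and $\hat r_i:=\ip{B_i}{\hat r}$.

We first bound the residual. Lemma \ref{lm:div}(a), applied to $X$ and to $Z$, gives
\begin{equation}\label{eq:rbound}
\|r\|\le\sqrt{\|u\|^2+\|v\|^2}\le(1+R)+(1+D)\le2R\ .
\end{equation}
By Lemma \ref{lm:div}(b), $\op{\Theta_k}\le\ln(2+R)$. So \eqref{eq:taylor} gives $\|\hat X^{\pm1}-X^{\pm1}\|\le2R\zeta\sqrt n$, and therefore
\begin{equation}\label{eq:rhat}
\|\hat r-r\|\le4R^{-3}\qquad\text{and}\qquad\|\hat r\|\le3R\ .
\end{equation}
Each $\ip{B_i}{r}$ equals $\ip{B_i}{u}$ or $-\ip{B_i}{v}$. Lemma \ref{lm:div}(c), applied to $X$ and to $Z$, thus gives
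\begin{equation}\label{eq:ri}
|\hat r_i|\le2\big(\sqrt R+R\sqrt\beta\big)+1\le3\sqrt R+2R\sqrt\beta\ .
\end{equation}

Next we check the hypotheses of Lemma \ref{lm:mgf}. We have $\Theta_{k+1}=\Theta_k+\sum_iY_i$, where the matrices $Y_i:=-\frac\eta p\mathbf 1_{\{i\in\mathcal I\}}\hat r_iB_i$ are independent, and
\[
M=-\eta\hat r\ ,\qquad Q=\frac{\eta^2}p\sum_i\hat r_i^{\,2}B_i^2\ .
\]
Since $p\ge\frac12(\beta+1/R)$, we have $p/\eta\ge8(1+R\beta)$. By \eqref{eq:ri},
\[
\op{Y_i}\le\frac{3\sqrt{R\beta}+2R\beta}{8(1+R\beta)}\le1\ .
\]
By \eqref{eq:rhat}, $\op M\le3/16$. Since $p\ge\beta$, also $\op Q\le\eta^2\|\hat r\|^2\le1/2$.

We apply Lemma \ref{lm:mgf} to $(\Theta_k,Y_i)$ and to $(-\Theta_k,-Y_i)$, and add the expected change in the linear part of $V$. This yields
\begin{equation}\label{eq:drift}
\E\,V(\Theta_{k+1})\le V(\Theta_k)-\eta\ip{u-v}{\hat r}+2\ip{X+X^{-1}}{M^2+Q}\ .
\end{equation}

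It remains to bound the last term. Write $X+X^{-1}=2I+E$, where $E\succeq0$ and $\tr E=\psi(\Theta_k)\le R$. Then
\[
\ip{X+X^{-1}}{M^2}\le(2+R)\,\eta^2\|\hat r\|^2\le2R\,\eta^2\|\hat r\|^2\ .
\]
By flatness,
\[
\ip{X+X^{-1}}{B_i^2}\le2\|B_i\|^2+R\op{B_i}^2\le2+R\beta\le2Rp\ ,
\]
where the last inequality holds for both possible values of $p$. Hence $\ip{X+X^{-1}}{Q}\le2R\eta^2\|\hat r\|^2$ as well. The last term of \eqref{eq:drift} is therefore at most
\[
8R\eta^2\|\hat r\|^2=\tfrac\eta2\|\hat r\|^2\le\eta\|r\|^2+16\eta R^{-6}\ .
\]
On the other hand $\|u-v\|\le3R$ by \eqref{eq:rbound}, so Lemma \ref{lm:identity} and \eqref{eq:rhat} give
\[
\ip{u-v}{\hat r}\ge\|r\|^2+\Delta(X,Z)-12R^{-2}\ .
\]
Substituting both bounds in \eqref{eq:drift} proves the lemma, since $12R^{-2}+16R^{-6}\le1/R$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:inner}}

\begin{proof}
Let $\tau$ be the first $k$ with $\psi(\Theta_k)>R$, or $K$ if there is none. Summing Lemma \ref{lm:step} up to this stopping time, and using Lemma \ref{lm:V}, we obtain
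\begin{equation}\label{eq:sum}
\E\,V(\Theta_\tau)+\eta\,\E\sum_{k<\tau}\Delta(e^{\Theta_k},Z)\le\ell\Delta_0+\frac{\eta K}R\ .
\end{equation}
Both terms on the left are nonnegative, and $5\ell\le\eta K\le6\ell$. Let $\mathcal E:=\{\kappa<\tau\}$. If $\mathcal E$ fails, then $\tau<K$, and so $V(\Theta_\tau)\ge R/2=50D\ell$ by Lemma \ref{lm:V}. Markov's inequality gives the first part of \eqref{eq:inner}.

Since $\kappa$ is uniform and independent of the iterates, \eqref{eq:sum} also gives
\[
\E\big[\Delta(e^{\Theta_\kappa},Z)\,\mathbf 1_{\mathcal E}\big]\le\Delta_0/5+1/R\ .
\]
On $\mathcal E$, \eqref{eq:taylor} gives $F^{\pm2}\preceq(1+\zeta)e^{\pm\Theta_\kappa}$, so that $\Delta(F^2,Z)\le(1+\zeta)\Delta(e^{\Theta_\kappa},Z)+2n\zeta$. Because $R\ge10^4$, the second part of \eqref{eq:inner} follows.

Since $\pi$ is positive, $\pi(\Theta_k)\succ0$ always. There are $K=\Ot(D)$ iterations. Each costs $\Ot(n^\omega)$ for $\hat X^{\pm1}$ and $\mathcal I$, and $O(ps)$ in expectation for the update. Finally $pK=\Ot(1+D\beta)$.
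\end{proof}

\section{How to Construct a Sparse and Flat Frame}\label{sec:frame}

An orthonormal basis of $L$ is what the complete preconditioner of \cite{XF} provides. We also need to span $L^\perp$, and a generic basis of that space can have $\Theta(n^4)$ nonzeros. A hierarchical basis is much smaller, and random signs make it flat.

\begin{theorem}\label{thm:frame}
Given $\bar A_1,\dots,\bar A_m$, one can construct in $\Ot(m^{\omega-1}n^2)$ operations a random adapted frame with at most $4n^2$ elements and size $\Ot(mn^2)$. With probability at least $1-(2n)^{-17}$, it is $\beta$-flat for
\begin{equation}\label{eq:beta}
\beta:=\min\Big\{1,\ \frac{40\,n\ln(2n)}m\Big\}\ .
\end{equation}
\end{theorem}

\begin{proof}
Identify $\Sn$ isometrically with $\mathbb R^N$, where $N=n(n+1)/2\ge m$, by listing the upper triangle with the off-diagonal entries multiplied by $\sqrt2$. Let $\bar A\in\mathbb R^{N\times m}$ have columns $\bar A_i$.

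\emph{A sparse orthonormal basis.} Split the coordinates into $\lfloor N/m\rfloor$ groups with sizes in $[m,2m)$, and make the groups the leaves of a balanced binary tree. For a node $w$, let $J_w$ be the set of coordinates below it, and let $\bar A_w$ be $\bar A$ with the rows outside $J_w$ set to zero. We construct, from the leaves upward, a matrix $U_w$ with $m$ orthonormal columns supported on $J_w$, whose range contains the range of $\bar A_w$.

At a leaf, let the columns of $O_w$ be the coordinate vectors of $J_w$. At a node with children $w'$ and $w''$, let $O_w:=[U_{w'}\ U_{w''}]$. In both cases $O_w$ has between $m$ and $2m$ orthonormal columns, and its range contains the range of $\bar A_w$. Let $Q_w$ be the square orthogonal factor in a full QR factorization of $O_w^\top\bar A_w$. Split $O_wQ_w=[U_w\ W_w]$, where $U_w$ consists of the first $m$ columns. Then $U_w$ has the required property, and $W_w$ has at most $m$ columns.

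By induction, the columns of $U_w$, of $W_w$, and of the matrices $W$ at all descendants of $w$ form an orthonormal basis of $\mathbb R^{J_w}$. At the root, the range of $U_{\rm root}$ contains $L$ and has dimension $m$, so it equals $L$. Hence the columns of all the $W_w$ form an orthonormal basis of $L^\perp$.

\emph{Flattening.} We now have at most $2N/m$ blocks, namely $U_{\rm root}$ and the $W_w$. Let $k$ be the power of two in $[m,2m)$. Pad each block with zero columns to width $k$. Then multiply it on the right by a diagonal matrix of independent uniform signs, and by the orthogonal Walsh--Hadamard matrix, whose entries are $\pm k^{-1/2}$. The resulting columns are the $B_i$, and there are at most $4N\le4n^2$ of them. For each block $W$ these operations preserve $WW^\top$ and the row support. Hence the $B_i$ form an adapted frame.

Each $B_i$ is distributed as $k^{-1/2}\sum_j\xi_jE_j$, where the $E_j\in\Sn$ are the orthonormal columns of its block and the $\xi_j$ are independent uniform signs. For a unit vector $x\in\mathbb R^n$, the linear map $E\mapsto Ex$ on $\Sn$ has norm at most $1$ and rank at most $n$. So $\sum_j\|E_jx\|^2\le n$, which means $\op{\sum_jE_j^2}\le n$. If $\beta<1$, then Fact \ref{fact}(c) with $\sigma^2=n/m$ gives $\Pr(\op{B_i}^2>\beta)\le2n\,(2n)^{-20}$, and a union bound gives the stated probability. If $\beta=1$, flatness follows from $\|B_i\|\le1$.

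\emph{Cost.} A block at node $w$ has $O(m|J_w|)$ nonzeros. The work at $w$ consists of one QR factorization of order $O(m)$ and a constant number of products with dimensions $|J_w|$, $O(m)$ and $O(m)$. This is $\Ot(|J_w|m^{\omega-1})$ operations. Since $\sum_w|J_w|=\Ot(N)$, the bounds on size and cost follow.
\end{proof}

\section{Overall Complexity for Semidefinite Programming}\label{sec:overall}

Algorithm \ref{alg:outer} alternates between rescaling and sampled centering. Its parameter $d\in[1,n]$ sets the length of a step along the central path. The choice $d=1$ corresponds to a short-step IPM, and $d=n$ divides the gap by four at each step.

\begin{algorithm}[htbp]
\SetAlgoLined
{\bf Input:} A centered pair $(\mu,G)=(\mu_0,G_0)$, a gap tolerance $\gamma>0$, and $d\in[1,n]$\;
Set $\theta\gets\sqrt{d/n}$, $\ D\gets100d$, $\ J\gets\lceil\log_4(600d)\rceil$, and $\beta$ as in \eqref{eq:beta}\;
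\While{$3n\mu>\gamma$}{
$\mu'\gets\mu/(1+\theta)^2$ and $G'\gets G$\;
\For{$j=0,\dots,J-1$}{
Form the rescaled problem for $(\mu',G')$ and a frame by Theorem \ref{thm:frame}\;
Run Algorithm \ref{alg:inner} to obtain $F$, and set $G'\gets G'F$\;
}
\lIf{$(\mu',G')$ is centered}{$(\mu,G)\gets(\mu',G')$}
}
{\bf Output:} The pair \eqref{eq:output}
\caption{Path following with rescaling and sampled centering}\label{alg:outer}
\end{algorithm}

\subsection{Computational guarantees}

\begin{theorem}\label{thm:path}
Under Assumption \ref{as}, Algorithm \ref{alg:outer} returns a feasible pair with duality gap at most $\gamma$. Its expected number of operations is
\[
\Ot\Big(\sqrt{n/d}\;(\T+dn^3)\,\log(2+n\mu_0/\gamma)\Big)\ .
\]
\end{theorem}

Our main theorem needs neither Assumption \ref{as} nor a starting point. Its accuracy guarantee is of the same kind as those in \cite{JKLPS,HJSTZ}.

\begin{theorem}\label{thm:main}
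Suppose that we are given $\varrho>0$ such that \eqref{P} has an optimal solution of trace at most $\varrho$, and let $f^\star$ be the optimal value. For every $\eps\in(0,1/2)$, a randomized algorithm returns $X\succeq0$ such that
\begin{equation}\label{eq:acc}
\ip CX\le f^\star+\eps\varrho\op C\qquad\text{and}\qquad\|\mathcal AX-b\|_1\le\eps\,\big\|b-\tfrac\varrho n\mathcal AI\big\|_1\ .
\end{equation}
Its expected number of operations is $\Ot\big((\T+n^4)\log(1/\eps)\big)$. This is $\Ot(n^{2\omega}\log(1/\eps))$ for all $m$, and it is $\Ot(m^\omega\log(1/\eps))$ when $m=\Theta(n^2)$. If $m\ge n$, the expected number of operations can be reduced to
\begin{equation}\label{eq:main}
\Ot\Big(\big(m^{\omega-1}n^2+m^{(\omega-1)/2}n^3\big)\log(1/\eps)\Big)\ .
\end{equation}
\end{theorem}

The output is always correct, and only the running time is random. With $d=n$ the algorithm performs polylogarithmically many factorizations per bit of accuracy. For $m=\Theta(n^2)$, the rest of the work is $\Ot(n^4)$ per bit even with classical matrix multiplication, which is nearly linear in the input size.

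\subsection{Proofs of Theorems \ref{thm:path} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:path}]
The pair $(\mu,G)$ is centered throughout, so the output is correct by Lemma \ref{lm:test}. Call one pass through the outer loop an attempt. We claim that, conditionally on the past, an attempt is accepted with probability at least $3/4$.

Let $\Delta_j$ be the divergence between $I$ and the target of $(\mu',G')$ after $j$ calls to Algorithm \ref{alg:inner}. Lemmas \ref{lm:test} and \ref{lm:move} give $\Delta_0\le3+3d\le6d$. Replacing $G'$ by $G'F$ replaces the target $Z$ by $F^{-1}ZF^{-1}$, so $\Delta_{j+1}=\Delta(F^2,Z)$.

Let $\mathcal G_j$ be the event that, in each of the first $j$ calls, both hypotheses of Theorem \ref{thm:inner} hold and its event $\mathcal E$ occurs. Put $e_j:=\E[\Delta_j\mathbf 1_{\mathcal G_j}]$. Theorem \ref{thm:inner} gives $e_{j+1}\le e_j/4+10^{-3}$, and hence $e_j\le6d\cdot4^{-j}+\frac43\cdot10^{-3}$. Since $J\le6d$, it follows that $\sum_{j<J}e_j\le9d$ and $e_J\le0.012$. Markov's inequality and Theorems \ref{thm:frame} and \ref{thm:inner} give
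\[
1-\Pr(\mathcal G_J)\le\sum_{j<J}\Big(\frac{e_j}D+(2n)^{-17}+\frac{e_j+1}{50D}\Big)\le0.1\ ,
\]
and $\Pr(\mathcal G_J\cap\{\Delta_J>0.1\})\le0.12$. So $\Delta_J\le0.1$ with probability at least $3/4$, and the claim follows from Lemma \ref{lm:test}.

An accepted attempt lowers $\ln\mu$ by $2\ln(1+\theta)\ge\theta$. The expected number of attempts is therefore $O(\sqrt{n/d}\,\log(2+n\mu_0/\gamma))$. Each attempt makes $J=\Ot(1)$ calls. By Theorems \ref{thm:inner} and \ref{thm:frame}, its conditional expected cost is
\[
\Ot\Big(\T+dn^\omega+\Big(1+\frac{dn}m\Big)mn^2\Big)=\Ot(\T+dn^3)\ .
\]
Multiplying the two bounds completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use a standard big-$M$ embedding. After scaling $b$ by $n/\varrho$, and $C$ by $1/\|C\|$ if $C\ne0$, we may assume that $\varrho=n$ and $\|C\|\le1$. If $C=0$ the first inequality of \eqref{eq:acc} is trivial. Otherwise $\varrho\op C\ge\sqrt n\ge1$. It is thus enough to achieve $\ip CX\le f^\star+\eps$ and the second inequality of \eqref{eq:acc}.

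Consider the SDP of order $n+2$ with data
\[
A_i':=\diag(A_i,\ b_i-\tr A_i,\ 0)\ \ (i\le m),\quad A_{m+1}':=I,\quad b':=(b,n+2),\quad C':=\diag(C,\ 5n/\eps,\ 0)\ .
\]
Its constraint matrices are linearly independent. It satisfies Assumption \ref{as}, because $I$ is primal feasible and is also one of the constraint matrices.

Let $\mu_0:=2\|C'\|$ and $G_0:=\mu_0^{-1/4}I$. In the problem rescaled by $(\mu_0,G_0)$, the matrix $I$ satisfies the primal equations, $I\in L$, and $\bar C=C'/\mu_0$. Hence $r(I)=P^\perp C'/\mu_0$, and $(\mu_0,G_0)$ is centered. Run Algorithm \ref{alg:outer} with $\gamma:=\eps$. Since $\mu_0=O(n/\eps)$, the expected cost is
\begin{equation}\label{eq:trade}
\Ot\big(\sqrt{n/d}\,(\T+dn^3)\log(1/\eps)\big)\ .
\end{equation}

Let $X\succeq0$ be the leading $n\times n$ block of the primal output, and let $t\ge0$ be its diagonal entry in position $n+1$. Then $b-\mathcal AX=t(b-\mathcal AI)$ and $\tr X\le n+2$. If $X^\star$ is optimal for \eqref{P} with $\tr X^\star\le n$, then $\diag(X^\star,0,n+2-\tr X^\star)$ is feasible for the embedding and has value $f^\star$. Therefore
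\[
\ip CX+\frac{5n}\eps\,t\le f^\star+\eps\ .
\]
This gives $\ip CX\le f^\star+\eps$. Since $f^\star\le n$ and $\ip CX\ge-(n+2)\ge-3n$, it also gives $t\le\eps$. This proves \eqref{eq:acc}.

Taking $d=n$ in \eqref{eq:trade} gives the first bound, and its two consequences follow from $m\le n^2$ and $\omega\ge2$. If $m\ge n$, then $\T\le2m^{\omega-1}n^2$, and the choice $d:=\min\{n,\,m^{\omega-1}/n\}\ge1$ gives \eqref{eq:main}.
\end{proof}

\section{Closing Remarks and Open Questions}

We have shown that central-path rescaling, followed by a sampled first-order method, solves an SDP with sufficiently many constraints at the cost of polylogarithmically many Newton steps per bit of accuracy. The result is theoretical. We have not tuned the constants, and we report no experiments. Three questions remain.

\textbf{1. Fewer constraints.} Is $\Ot(\T\log(1/\eps))$ attainable for every $m\ge n$? Theorem \ref{thm:inner} would give this from a frame of size $\Ot(mn^2)$ with $\beta=\Ot(1/n)$. No such frame exists when all matrices in $L$ have rank much smaller than $n$, so a new idea is needed.

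\textbf{2. Sparse data.} Rescaling makes the $A_i$ dense, and our bounds do not benefit from sparsity. It would be useful to sample flat equations without forming them explicitly.

\textbf{3. Other cones.} Lemma \ref{lm:identity} uses only the orthogonality of $L$ and $L^\perp$, and Lemma \ref{lm:move} has analogues for symmetric cones \cite{Permenter}. The rescaling of \cite{XF} applies to any logarithmically homogeneous self-concordant barrier. We do not know what should replace the potential $\psi$ in that generality.

\appendix
\section{Proof of Lemma \ref{lm:div}}\label{app:div}

\begin{proof}
Let $e^{t_1},\dots,e^{t_n}$ be the eigenvalues of $Y$, and put $\delta_j:=e^{t_j}+e^{-t_j}-2\ge0$, so that $\delta=\sum_j\delta_j$.

Part (a) follows from $(e^{t_j}-1)^2+(e^{-t_j}-1)^2=\delta_j(2+\delta_j)$. Part (b) follows from $t_j^2\le\delta_j$ and $e^{|t_j|}\le2+\delta_j$.

For (c), note that
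\[
|e^{\pm t_j}-1|\le e^{|t_j|}-1=\delta_j+(1-e^{-|t_j|})\le\delta_j+\sqrt{\delta_j}\ .
\]
In an eigenbasis of $Y$ this gives $|\ip B{Y^{\pm1}-I}|\le\sum_j|B_{jj}|(\sqrt{\delta_j}+\delta_j)\le\sqrt\delta\,\|B\|+\delta\op B$.

For (d), observe that for $t>0$,
\[
\frac{t(e^t-e^{-t})}{e^t+e^{-t}-2}=t+\frac{2t}{e^t-1}\le t+2\ .
\]
By symmetry $t_j(e^{t_j}-e^{-t_j})\le\delta_j(2+|t_j|)$ for all $j$. Sum over $j$ and use (b).

For (e), let $\alpha:=\Delta(W,I)\le1$. Expanding \eqref{eq:div} gives
\[
\Delta(W,Y)=\alpha+\delta+\ip{W-I}{Y^{-1}-I}+\ip{W^{-1}-I}{Y-I}\ .
\]
By the Cauchy--Schwarz inequality and (a), the last two terms sum to at most $(1+\alpha)(1+\delta)$. Hence $\Delta(W,Y)\le3+3\delta$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AC} N.~Ailon and B.~Chazelle. The fast Johnson--Lindenstrauss transform and approximate nearest neighbors. \emph{SIAM J. Comput.}, 39, 2009.
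\bibitem{ABCR} B.~Alpert, G.~Beylkin, R.~Coifman, and V.~Rokhlin. Wavelet-like bases for the fast solution of second-kind integral equations. \emph{SIAM J. Sci. Comput.}, 14, 1993.
\bibitem{BLLSSSW} J.~van den Brand, Y.~T. Lee, Y.~P. Liu, T.~Saranurak, A.~Sidford, Z.~Song, and D.~Wang. Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. In \emph{STOC}, 2021.
\bibitem{CJST} Y.~Carmon, Y.~Jin, A.~Sidford, and K.~Tian. Coordinate methods for matrix games. In \emph{FOCS}, 2020.
\bibitem{CLS} M.~B. Cohen, Y.~T. Lee, and Z.~Song. Solving linear programs in the current matrix multiplication time. In \emph{STOC}, 2019.
\bibitem{DDH} J.~Demmel, I.~Dumitriu, and O.~Holtz. Fast linear algebra is stable. \emph{Numer. Math.}, 108, 2007.
\bibitem{DGHL} J.~Demmel, L.~Grigori, M.~Hoemmen, and J.~Langou. Communication-optimal parallel and sequential QR and LU factorizations. \emph{SIAM J. Sci. Comput.}, 34, 2012.
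\bibitem{DLSW} M.~L. Do\u{g}an, V.~Lysikov, K.~Sakabe, and M.~Walter. Tensor value and the 9/4 bound for matrix multiplication. arXiv:2611.09716, 2026.
\bibitem{GHS} U.~Ghai, E.~Hazan, and Y.~Singer. Exponentiated gradient meets gradient descent. In \emph{ALT}, 2020.
\bibitem{HJSTZ} B.~Huang, S.~Jiang, Z.~Song, R.~Tao, and R.~Zhang. Solving SDP faster: A robust IPM framework and efficient implementation. In \emph{FOCS}, 2022.
\bibitem{JKLPS} H.~Jiang, T.~Kathuria, Y.~T. Lee, S.~Padmanabhan, and Z.~Song. A faster interior point method for semidefinite programming. In \emph{FOCS}, 2020.
\bibitem{JLSW} H.~Jiang, Y.~T. Lee, Z.~Song, and S.~C. Wong. An improved cutting plane method for convex optimization, convex-concave games, and its applications. In \emph{STOC}, 2020.
\bibitem{LSW} Y.~T. Lee, A.~Sidford, and S.~C. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. In \emph{FOCS}, 2015.
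\bibitem{ABIP} T.~Lin, S.~Ma, Y.~Ye, and S.~Zhang. An ADMM-based interior-point method for large-scale linear programming. \emph{Optim. Methods Softw.}, 36, 2021.
\bibitem{OpenAI} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, \texttt{github.com/openai/math}, October 2026.
\bibitem{Permenter} F.~Permenter. A geodesic interior-point method for linear optimization over symmetric cones. \emph{SIAM J. Optim.}, 33, 2023.
\bibitem{Renegar} J.~Renegar. \emph{A Mathematical View of Interior-Point Methods in Convex Optimization}. SIAM, 2001.
\bibitem{SL} F.~Sch\"opfer and D.~A. Lorenz. Linear convergence of the randomized sparse Kaczmarz method. \emph{Math. Program.}, 173, 2019.
\bibitem{SZ} Z.~Song and R.~Zhang. A matrix Lee--Sidford barrier and faster semidefinite programming. arXiv:2611.30757, 2026.
\bibitem{Spingarn} J.~E. Spingarn. Partial inverse of a monotone operator. \emph{Appl. Math. Optim.}, 10, 1983.
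\bibitem{SV} T.~Strohmer and R.~Vershynin. A randomized Kaczmarz algorithm with exponential convergence. \emph{J. Fourier Anal. Appl.}, 15, 2009.
\bibitem{Tropp} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12, 2012.
\bibitem{VB} L.~Vandenberghe and S.~Boyd. Semidefinite programming. \emph{SIAM Review}, 38, 1996.
\bibitem{XF} Z.~Xiong and R.~M. Freund. The role of level-set geometry on the performance of PDHG for conic linear optimization. arXiv:2406.01942, 2024.
\bibitem{XF2} Z.~Xiong and R.~M. Freund. Level-set geometry and the theoretical performance of PDHG for conic linear optimization. arXiv:2609.19097, 2026.
\end{thebibliography}

\end{document}
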